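\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\PH}{\operatorname{PH}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cU}{\mathcal U}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\vep}{\varepsilon}

\title[Removing zero exponents by smooth perturbations]{Removing zero exponents by smooth perturbations, in any center dimension}
\author{Claude}
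\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The integrated exponent of an invariant sub-bundle is the average rate at which a volume preserving diffeomorphism expands volume along it. We prove that the integrated exponent of any bundle of a partially hyperbolic splitting can be changed by a volume preserving perturbation that is arbitrarily small in the $C^r$ topology, for every $2\le r\le\infty$. For $r=1$ this is a theorem of Baraviera and Bonatti. The bundles may have any dimension. We assume no center bunching, accessibility, integrability or smoothness of the splitting.

It follows that the integrated center exponent is non-zero on a $C^1$ open and $C^r$ dense set of conservative partially hyperbolic diffeomorphisms, and that on this set no center foliation with compact leaves is absolutely continuous. In open sets of ergodic diffeomorphisms whose center splits into line bundles, non-uniform hyperbolicity is $C^r$ dense.
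\end{abstract}

\maketitle

\setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $d\ge2$ with a smooth probability volume $m$. For $r\in\{2,3,\dots,\infty\}$, let $\Diff^r_m(M)$ be the space of $C^r$ diffeomorphisms preserving $m$. A continuous $Df$-invariant splitting $TM=E_1\oplus\dots\oplus E_k$ into $k\ge2$ non-trivial bundles is \emph{dominated} if, for some Riemannian metric, $|Df\,v|>|Df\,w|$ for all unit vectors $v\in E_i(x)$ and $w\in E_{i+1}(x)$. We call it \emph{partially hyperbolic} if, in addition, $E_1$ is uniformly expanded or $E_k$ is uniformly contracted. Such a splitting persists under $C^1$ perturbations. Its \emph{integrated exponents}
$$
\Lambda_i(f)=\int\log\Jac(Df|E_i)\,dm
$$
are continuous in the $C^1$ topology and add up to zero. The number $\Lambda_i(f)$ is the mean of the sum of the Lyapunov exponents along $E_i$.

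Can these numbers always be moved by a small perturbation? The question goes back to Shub and Wilkinson \cite{SW}, who created a positive center exponent by a $C^\infty$ small perturbation of an automorphism of the $3$-torus. Ruelle \cite{R03} and Dolgopyat \cite{D} did the same near other algebraic systems. Their arguments compute a second derivative, using the smoothness of the unperturbed bundles. Baraviera and Bonatti \cite{BB} treated every dominated splitting, with a local perturbation which is small only in the $C^1$ topology. See \cite[Section 5]{W} and \cite{GT} for accounts of the problem.

In higher regularity, Saghin, Valenzuela-Henr\'iquez and V\'asquez \cite{SVV} proved that an integrated exponent is differentiable when the H\"older exponents of the two complementary bundles add up to more than one. They also showed that critical points with a $C^1$ splitting are not flat. Marin \cite{Mar} used the invariance principle to remove zero exponents from a class of pinched and bunched symplectic maps with two-dimensional center. Our main result needs no condition of this kind.

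\begin{main}\label{main.A}
Let $2\le r\le\infty$, and let $f\in\Diff^r_m(M)$ have a partially hyperbolic splitting $E_1\oplus\dots\oplus E_k$. Let $c_1,\dots,c_k$ be real numbers, not all equal. Then
$$\Lambda=c_1\Lambda_1+\dots+c_k\Lambda_k$$
is not constant on any $C^r$ neighborhood of $f$ in $\Diff^r_m(M)$.

Moreover, for each integer $2\le R<r$ there is $C>0$ such that, for every small $s>0$, some $g\in\Diff^r_m(M)$ satisfies $d_{C^R}(f,g)\le s$ and $|\Lambda(g)-\Lambda(f)|\ge s^C$.
\end{main}

For a volume preserving map, a dominated splitting with a one-dimensional extreme bundle is partially hyperbolic. So the theorem covers all dominated splittings in dimension three. In higher dimension it leaves out the splittings in which neither extreme bundle is uniformly hyperbolic. Like \cite{BB}, it does not separate the individual exponents inside a bundle.

When $E_1$ is the strong unstable bundle, $\Lambda_1$ is the partial entropy of $m$ along the strong unstable foliation, in the sense of Yang \cite{Y}. Thus the partial entropy of the volume is nowhere locally constant.

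\subsection{Center exponents}

For $\mathbf d=(d_1,\dots,d_k)$, let $\PH^r_m(\mathbf d)$ be the set of $f\in\Diff^r_m(M)$ having a partially hyperbolic splitting with $\dim E_i=d_i$. It is $C^1$ open, and the splitting is unique.

\begin{main}\label{main.B}
For all $2\le r\le\infty$ and all $\mathbf d$, the diffeomorphisms whose integrated exponents $\Lambda_1,\dots,\Lambda_k$ are all non-zero form a $C^1$ open and $C^r$ dense subset of $\PH^r_m(\mathbf d)$.
\end{main}

In particular, for a splitting $E^u\oplus E^c\oplus E^s$ with a center of any dimension, a $C^r$ small perturbation makes the sum of the center exponents non-zero on a set of positive volume.

\subsection{Non-uniform hyperbolicity}

A volume preserving diffeomorphism is \emph{non-uniformly hyperbolic} if none of its Lyapunov exponents vanishes, almost everywhere. Bochi, Fayad and Pujals \cite{BFP} deduced from \cite{BB} that this property is $C^1$ dense among stably ergodic diffeomorphisms. We obtain a $C^r$ version when the center splits into line bundles.

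\begin{maincor}\label{main.C}
Let $\mathcal O\subset\PH^r_m(\mathbf d)$ be a $C^r$ open set of ergodic diffeomorphisms with $E_1$ uniformly expanded, $E_k$ uniformly contracted and $d_2=\dots=d_{k-1}=1$. Then a $C^1$ open and $C^r$ dense subset of $\mathcal O$ consists of non-uniformly hyperbolic diffeomorphisms.
\end{maincor}

When there is a single center line bundle, accessibility is $C^1$ open and $C^r$ dense \cite{RRU}, and it implies ergodicity \cite{RRU,BW}. Yang \cite{Y} proved that an accessible conservative $C^2$ map of this type with non-zero center exponent is $C^1$ robustly transitive. In this case, therefore, his hypotheses hold on a $C^r$ dense set. For the $C^1$ density of robust transitivity, see Crovisier and Potrie \cite{CP}.

\subsection{Pathological foliations}

The examples of \cite{SW} have a center foliation which is not absolutely continuous. This phenomenon was studied further in \cite{RW,HP,AVW}. For compact leaves of any dimension, it is typical in every regularity.

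\begin{maincor}\label{main.D}
Among the diffeomorphisms in $\Diff^r_m(M)$ with a dominated splitting $E^u\oplus E^c\oplus E^s$ of given positive dimensions, $E^u$ uniformly expanded and $E^s$ uniformly contracted, there is a $C^1$ open and $C^r$ dense subset on which no invariant center foliation with compact leaves is absolutely continuous.
\end{maincor}

\subsection{The method}

A perturbation changes the derivative, and it also displaces the orbits. Since the invariant bundles are only H\"older continuous, the second effect may a priori be much larger than the first when the perturbation is $C^r$ small. We deal with this in two steps.

The first step is a transfer of mass. We find two orbit segments whose initial points are close, whose final points are close, and whose Jacobians differ. We remove a small mass $\vep$ from each point of one segment and add it to the other. The new measure is invariant under a map that differs from the old one only near the endpoints. By Moser's theorem \cite{Mo}, this map is conjugate to a conservative perturbation of $f$. The exponent changes by $\vep$ times the difference of the log-Jacobians, plus the effect of the correction at the endpoints. Comparing Birkhoff sums around such a loop is an idea familiar from Liv\v sic theory, compare \cite{KK}.

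The second step shows that the effect of the correction is much smaller, on average over a finite-dimensional family of auxiliary perturbations. We cancel a displacement by varying the parameters of this family, and integrate by parts. A parameter can be used only when the orbit reaches a place it has not visited before. Until then, the displacement grows. But an orbit which retraces its past carries almost no entropy along the unstable foliation, and so has small probability. Domination makes these two effects balance.

Integration by parts along an adapted direction is modeled on the work of Bismut \cite{Bi} and of Hairer and Mattingly \cite{HM} on stochastic equations. Integrating the unstable component of a displacement by parts is classical in linear response \cite{R97,D}. Families of many local perturbations were used by Tsujii \cite{T}. The obstacle that recurrent orbits present for such families is a central theme of Kaloshin and Hunt \cite{KH}.

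\medskip
\noindent{\bf Outline of the work.}
Section~\ref{s.prelim} expands the Jacobians into terms depending on finite pieces of orbit. Section~\ref{s.recurrence} estimates the recurrence along unstable leaves and produces the two segments. The averaged estimate is proved in Section~\ref{s.random}, and Theorem~\ref{main.A} in Section~\ref{s.transfer}. Section~\ref{s.consequences} contains the remaining proofs. The appendix constructs the correction at the endpoints.

\section{Preliminary}\label{s.prelim}

From now on $f$ and $\Lambda$ are as in Theorem~\ref{main.A}, and $R$ is an integer with $2\le R\le r$. Passing to $f^{-1}$ if necessary, we assume that $E_1$ is uniformly expanded. Since $\sum\Lambda_i=0$, we may normalize $c_k=0$ and $\sum c_i^2=1$. Write $d_i=\dim E_i$.

Let $\cU$ be the set of $C^2$ diffeomorphisms, not necessarily conservative, which lie in a fixed small $C^1$ neighborhood of $f$ and at $C^2$ distance at most $1$ from $f$. The letter $C$ denotes constants which depend on $f$, $\Lambda$ and $R$, but not on $g\in\cU$. Let $b\ge2$ be a Lipschitz constant for all $g^{\pm1}$, $g\in\cU$. Norms in $L^1$ and $W^{1,1}$ refer to $m$.

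\subsection{Unstable discs}\label{ss.discs}

We use an adapted metric \cite{Go}. We may take it smooth, and such that a smooth splitting $\hat E_1\oplus\dots\oplus\hat E_k$, very close to the invariant one, is orthogonal. Put $\hat F=\hat E_2\oplus\dots\oplus\hat E_k$. For a $d_1$-plane $H$ transverse to $\hat F$, let $\pi_H$ be the projection onto $\hat F$ along $H$.

There are a narrow cone field around $\hat E_1$, forward invariant under every $g\in\cU$, and a smooth function $\lambda:M\to(1,\infty)$, such that for every $d_1$-plane $H\subset T_xM$ in the cone
\begin{equation}\label{eq.lambda}
|Dg\,v|\ge\lambda(x)|v|\quad(v\in H),\qquad
|\pi_{Dg(H)}Dg\,w|\le\lambda(x)|w|\quad(w\in\hat F(x)).
\end{equation}

We use the following standard consequences; see \cite{PS} and \cite[Chapter 11]{BDV}. Let $D$ be a $d_1$-disc tangent to the cone field with bounded second fundamental form. Then the discs $g^t(D)$, $t\ge0$, have uniformly bounded second fundamental forms. The functions $\log\Jac(Dg^{-t}|Tg^t(D))$ and $\sum_{s=1}^t\log\lambda\circ g^{-s}$ are uniformly Lipschitz on $g^t(D)$. The same holds on the strong unstable leaves of $g$.

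Let $D(y,\ell)$ be the ball of radius $\ell$ in the strong unstable leaf of $y$. Integrals over subsets of a leaf or of a disc refer to its Riemannian volume. Absolute continuity of the strong unstable foliation gives, for $F\ge0$ and small $\ell$,
\begin{equation}\label{eq.ac}
\int_{B(z,\ell)}F\,dm\le C\ell^{d-d_1}\sup_y\int_{D(y,C\ell)}F.
\end{equation}

\subsection{Expansion of the Jacobians}

For $1\le j<k$, put $c_j'=c_j-c_{j+1}$ and $\hat E^j=\hat E_1\oplus\dots\oplus\hat E_j$. Let $\hat F^j$ be the orthogonal complement of $\hat E^j$, and $\hat\pi^j$ the orthogonal projection onto $\hat E^j$. Let $E^j_g\oplus F^j_g$ be the corresponding dominated splitting of $g\in\cU$. For a $g$-invariant probability $\mu$, set
$$
\Lambda(g,\mu)=\sum_jc_j'\int\log\Jac(Dg|E^j_g)\,d\mu .
$$
This number is invariant under smooth conjugacy, and $\Lambda(g,m)=\Lambda(g)$.

A \emph{chain} is a sequence of linear maps $A_t:T_{x_t}M\to T_{x_{t+1}}M$, $0\le t<n$, each close to the $1$-jet of $f$ at $x_t$. Define $\phi^0=0$ and
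$$
\phi^n=\sum_jc'_j\log\frac{|\det(\hat\pi^jA_{n-1}\cdots A_1A_0|\hat E^j)|}{|\det(\hat\pi^jA_{n-1}\cdots A_1|\hat E^j)|},
\qquad \Psi_n=\phi^n-\phi^{n-1}.
$$
For the chain $A_t=Dg(g^tx)$ we write $\phi^n(g,x)$ and $\Psi_n(g,x)$.

\begin{lemma}\label{l.expansion}
There are $\kappa,\theta\in(0,1)$ with the following properties.
\begin{itemize}
\item[(1)] The function $\Psi_n$ and its partial derivatives in each $A_t$ are bounded by $C\kappa^n$. Its second derivatives are bounded by $C^n$.
\item[(2)] The function $\phi_g(x)=\sum_{n\ge1}\Psi_n(g,x)$ is uniformly $\theta$-H\"older in $x$, and in $g\in\cU$ for the $C^1$ distance. For every $g$-invariant probability $\mu$, one has $\int\phi_g\,d\mu=\Lambda(g,\mu)$.
\item[(3)] There are uniformly $\theta$-H\"older functions $U_g$ such that, if $Dg^n$ maps each $E^j_f(x)$ onto $E^j_f(g^nx)$, then
$$
\sum_{t<n}\phi_g(g^tx)=\sum_jc'_j\log\Jac(Dg^n|E^j_f(x))+U_g(g^nx)-U_g(x).
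$$
\end{itemize}
\end{lemma}

\begin{proof}
The $j$-th logarithm in $\phi^n$ equals $\log|\det(\Pi A_0|\hat E^j)|$, where $\Pi$ is the projection onto $\hat E^j$ along $(A_{n-1}\cdots A_1)^{-1}\hat F^j$. By domination, these planes converge exponentially fast in $n$. Hence $|\Psi_n|\le C\kappa^n$, and this remains true for a slightly larger set of chains.

As a function of a single $A_t$, the logarithm of each determinant is a constant plus $\log|\det(\Pi A_t\iota)|$, up to terms not involving $A_t$. Here $\iota$ parametrizes a plane close to $\hat E^j$ as a graph, and $\Pi$ projects along a plane close to $\hat F^j$. So the second derivative of $\Psi_n$ in $A_t$ is bounded by $C$. Interpolation bounds the first derivative by $C\kappa^{n/2}$, and we rename $\kappa$. The determinants are at least $C^{-n}$, which bounds all second derivatives by $C^n$. This proves (1).

The function $\Psi_n(g,x)$ is $C^n$-Lipschitz in $x$ and in $g$. Together with (1), this gives the H\"older bounds. The invariant bundles are uniformly H\"older for the same reason.

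The $j$-th term of $\phi_g$ is the log-Jacobian of $Dg$ acting on $TM/F^j_g\cong\hat E^j$. Comparing it with the action on $E^j_g$ gives the integral formula. Comparing it with the action on $E^j_f$ gives (3), with $U_g=\sum_jc'_j\log\Jac(\Pi^j_g|E^j_f)$, where $\Pi^j_g$ is the projection onto $\hat E^j$ along $F^j_g$.
\end{proof}

\subsection{Kicks}

Let $Y$ be a $C^1$ vector field with flow $\varphi_s$, and let $1\le t\le n$. In the composition $g^n$, replace the $t$-th factor by $\varphi_s\circ g$, keeping the initial point $x$ fixed. Evaluate $\Psi_n$ on the resulting chain, and denote the derivative at $s=0$ by $\partial^Y_t\Psi_n(g,x)$. We call this a \emph{kick at time $t$}. For a family with $\partial_sg_s=Y_s\circ g_s$, the chain rule gives
\begin{equation}\label{eq.chainrule}
\partial_s\Psi_n(g_s,x)=\sum_{t=1}^n\partial_t^{Y_s}\Psi_n(g_s,x).
\end{equation}

Fix a metric connection $\nabla$ preserving the bundles $\hat E_i$. The function $\Psi_n$ is unchanged when the $A_t$ are conjugated by isometries preserving these bundles. So its derivative along a family of chains is $\sum_t\langle\partial\Psi_n/\partial A_t,\nabla A_t\rangle$. Write $x_t=g^tx$, and define covectors at $x_t$ by
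\begin{equation}\label{eq.xi}
\zeta_t(w)=\langle\partial\Psi_n/\partial A_t,\nabla_wDg\rangle,\qquad
\xi_n=0,\qquad \xi_t=\zeta_t+\xi_{t+1}\circ Dg .
\end{equation}
Then $|\zeta_t|\le C\kappa^n$ and $\xi_0=d_x\Psi_n$. A kick at time $t$ changes $A_{t-1}$, and moves each $x_s$, $s\ge t$, with velocity $Dg^{s-t}Y(x_t)$. Therefore
\begin{equation}\label{eq.kick}
\partial^Y_t\Psi_n=\xi_t(Y(x_t))+B_t\big(Y(x_t),\nabla Y(x_t)\big),
\end{equation}
where $B_t$ is linear and $|B_t|\le C\kappa^n$. The $C^1$ norm of $B_t$, as a function of $x_t$, is at most $C^n$.

\begin{lemma}\label{l.short}
If $g\in\cU$ preserves a probability $\mu$ whose density has $C^1$ norm at most $2$, then $\big|\int\partial_t^Y\Psi_n\,d\mu\big|\le C^n\|Y\|_{L^1}$.
\end{lemma}

\begin{proof}
In \eqref{eq.kick}, take $x_t$ as the variable of integration, use $|\xi_t|\le C^n$, and integrate the term containing $\nabla Y$ by parts.
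\end{proof}

\subsection{Two analytic tools}\label{ss.tools}

The first is the trace inequality of Meyers and Ziemer \cite{MZ}, transferred to $M$ by a partition of unity.

\begin{proposition}\label{p.trace}
If a Borel measure $\nu$ satisfies $\nu(B(z,\ell))\le K\ell^{d-1}$ for all $z\in M$ and $\ell>0$, then $\int|V|\,d\nu\le CK\|V\|_{W^{1,1}}$ for every $C^1$ vector field $V$.
\end{proposition}

The second is the usual divergence-free cutoff. We use charts, with uniform bounds, in which $m$ is Lebesgue measure \cite{Mo}. Let $X$ be a constant vector field, or a linear one with trace zero. Then $\iota_Xdx$ has a homogeneous polynomial primitive. Cutting off this primitive at scale $\ell$ gives a divergence-free field supported in $B(0,\ell)$ and equal to $X$ on $B(0,\ell/2)$. For $j\ge1$, its $C^j$ norm is $O(\ell^{-j})$ in the constant case and $O(\ell^{1-j})$ in the linear case.

\section{Recurrence along unstable leaves}\label{s.recurrence}

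Given a small $\rho>0$, put
$$
N=\lfloor(\log\rho)^2\rfloor,\qquad L=\lfloor|\log\rho|/(2\log b)\rfloor .
$$
Thus $b^L\le\rho^{-1/2}$. For any fixed $C$ and $\gamma>0$, if $\rho$ is small then
\begin{equation}\label{eq.subexp}
(CN^2)^{n/L+1}\le\rho^{-1/2}e^{\gamma n}\qquad\text{for all }n\ge0.
\end{equation}

\begin{definition}
Let $g\in\cU$, and let $Z\subset M$ have at most $N$ points. A point $y$ is \emph{old} if $d(y,Z)\le2\rho$, or if $d(y,g^{-p}y)\le2\rho$ for some $1\le p\le N$. The \emph{weight} of $y$ is
$$
W_n(y)=\prod_{0\le t<n,\ g^ty\text{ old}}\lambda(g^ty).
$$
\end{definition}

The goal of this section is the following estimate.

\begin{proposition}\label{p.weight}
Let $\gamma>0$. If $\rho$ is small, then for all $g$ and $Z$ as above, all $n\le N$, $z\in M$ and $\ell>0$,
$$
\int_{B(z,\ell)}W_n\,dm\le\rho^{-1}e^{\gamma n}\ell^{d-1}.
$$
\end{proposition}

\subsection{Discs of definite size}

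Fix $r_0>0$ so small that, for points at leaf distance at most $4br_0$ in a strong unstable leaf, the leaf distance is at most $4/3$ times the distance in $M$. For $F\ge0$, write $[F]=\sup_y\int_{D(y,r_0)}F$.

\begin{lemma}\label{l.average}
Let $X$ be a measurable subset of a leaf, let $\tau\ge0$, and put $X^\tau=\bigcup_{y\in X}g^{-\tau}D(g^\tau y,r_0)$. Then $\int_XF\circ g^\tau\le C\vol(X^\tau)\,[F]$.
\end{lemma}

\begin{proof}
Let $J$ be the Jacobian of $g^{-\tau}$ along the leaves. By bounded distortion, $J(y)\le C\int_{D(y,r_0)}J$. By Fubini's theorem,
$$
\int_XF\circ g^\tau=\int_{g^\tau X}FJ\le C\int_{g^\tau(X^\tau)}J(y')\Big(\int_{D(y',r_0)}F\Big)dy'\le C\vol(X^\tau)[F].\qedhere
$$
\end{proof}

\begin{lemma}\label{l.blocks}
One has $[W_n]\le C(CN^2)^{n/L+1}$.
\end{lemma}

\begin{proof}
Let $w(y)$ be the unstable Jacobian of $g^L$ at $y$ if one of the points $y,\dots,g^{L-1}y$ is old, and let $w(y)=1$ otherwise. Put $F_l=\prod_{i<l}w\circ g^{iL}$. By \eqref{eq.lambda}, the unstable Jacobian of $g$ is at least $\lambda$. So $W_n\le F_{\lceil n/L\rceil}$, and it suffices to prove that $[F_l]\le CN^2[F_{l-1}]$.

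Let $D=D(y_0,r_0)$. Let $D'$ be the set of $y\in D$ such that $g^ty$ is old for some $0\le t<L$. Then
$$
\int_DF_l\le\int_DF_{l-1}\circ g^L+\int_{g^L(D')}F_{l-1}.
$$
The first term is at most $C[F_{l-1}]$, by Lemma~\ref{l.average}. It remains to cover $g^L(D')$ by $CN^2$ discs of radius $r_0$.

Divide $D'$ into at most $2LN\le 2N^2$ classes, according to a time $t$ at which $g^ty$ is old and to the point $z\in Z$, or the integer $p$, which makes it so. We claim that two points $y,y'$ of one class satisfy
\begin{equation}\label{eq.sameclass}
d(g^sy,g^sy')\le3r_0\qquad\text{for }0\le s\le L.
\end{equation}
For a class $(t,z)$, both $g^sy$ and $g^sy'$ are within $2\rho b^L\le2\rho^{1/2}$ of $g^{s-t}z$. For a class $(t,p)$, we have $d(g^sy,g^{s-p}y)\le2\rho^{1/2}$ for all $0\le s\le L$. Iterating, $g^sy$ is within $2L\rho^{1/2}$ of $g^{s'}y$, where $s'\le0$ depends only on $s$ and $p$. The same holds for $y'$, and $d(g^{s'}y,g^{s'}y')\le2r_0$. This proves \eqref{eq.sameclass} for small $\rho$.

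By the choice of $r_0$ and induction on $s$, the leaf distance from $g^sy$ to $g^sy'$ is at most $4r_0$. So the image of each class under $g^L$ is covered by $C$ discs of radius $r_0$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.weight}}

It suffices to consider small $\ell$, since $M$ is covered by finitely many balls of any fixed radius. For $y\in D(y_0,\ell)$, let $\tau(y)$ be the least $\tau$ such that $\prod_{t<\tau}\lambda(g^ty)\ge1/\ell$.

If $\tau(y)>n$, then $W_n(y)\le1/\ell$. If $\tau(y)=\tau\le n$, then
$$W_n(y)\le C\ell^{-1}W_n(g^\tau y).$$
In this case, \eqref{eq.lambda} and the bounded distortion of $\lambda$ give $g^{-\tau}D(g^\tau y,r_0)\subset D(y_0,C\ell)$. Apply Lemma~\ref{l.average} to each level set of $\tau$. We obtain
$$
\int_{D(y_0,\ell)}W_n\le C(n+1)\,\ell^{d_1-1}\,(1+[W_n]).
$$
The proposition follows from \eqref{eq.ac}, Lemma~\ref{l.blocks} and \eqref{eq.subexp}, since $C(N+1)\le\rho^{-1/2}$ for small $\rho$. \qed

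\subsection{Segments with an isolated point}

\begin{lemma}\label{l.segments}
There is $K>0$ with the following property. Let $0<\eta<1$, let $\delta>0$ be small, and put $\rho=\delta^\eta$ and $T=\lceil K|\log\delta|\rceil$. Then there are orbit segments $x_t=f^tx$ and $y_t=f^ty$, $0\le t\le T$, and a time $0<t_*<T$, such that:
\begin{itemize}
\item[(1)] $d(x_0,y_0)\le\delta$ and $d(x_T,y_T)\le\delta$;
\item[(2)] $x_{t_*}$ is at distance more than $\rho$ from every $y_t$, and from every $x_t$ with $t\ne t_*$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $K_0$ such that no ball of small radius $\rho$ contains more than $K_0$ points at mutual distance greater than $\rho$. Put $\gamma=(\log\min\lambda)/(2K_0+2)$ and $K=(2d+2)/\gamma$. For small $\delta$ we have $T+1\le N$.

Cover $M$ by $C\delta^{-d}$ measurable sets of diameter at most $\delta$. Two of them, $X_1$ and $X_2$, are such that $X=X_1\cap f^{-T}X_2$ has volume at least $C^{-1}\delta^{2d}$. Fix $y\in X$ and let $Z=\{y_0,\dots,y_T\}$. Every $x\in X$ satisfies (1).

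Suppose that, for some $x\in X$, no time in $[0,T]$ satisfies (2). Call $t$ \emph{new} if $x_t$ is at distance more than $\rho$ from $Z\cup\{x_s:s<t\}$. For each new $t$ there is $t'>t$ with $d(x_t,x_{t'})\le\rho$, and $t'$ is not new. Each $t'$ arises from at most $K_0$ new times. So at least $(T+1)/(K_0+1)$ times are not new. The corresponding points are old, and hence $W_T(x)\ge C^{-1}e^{2\gamma T}$.

If this happened for all $x\in X$, Proposition~\ref{p.weight} would give
$$m(X)\le C\rho^{-1}e^{-\gamma T}\le C\delta^{2d+1},$$
which is false for small $\delta$. So some $x\in X$ has a time $t_*$ satisfying (2). It differs from $0$ and $T$ because $\delta<\rho$.
\end{proof}

\section{Averaging over local perturbations}\label{s.random}

\subsection{The family}\label{ss.family}

Let $\rho$, $N$ and $Z$ be as in Section~\ref{s.recurrence}. Take a net in $M$ at a scale comparable to $\rho^2$. At each point of the net, cut off the $d$ coordinate fields as in Subsection~\ref{ss.tools}. Discard the points within $3\rho/4$ of $Z$. This gives smooth divergence-free fields $Y_q$, indexed by a set $I$ with $\#I\le C\rho^{-2d}$, with the following properties:
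\begin{itemize}
\item $Y_q$ is supported in a ball of radius $\rho^2/2$, and $\|Y_q\|_{C^j}\le C\rho^{-2j}$ for $j\le R$;
\item the concentric closed balls $O_q$ of radius $\rho^2$ have bounded overlap, and avoid the $\rho/2$-neighborhood of $Z$;
\item at each $y$ with $d(y,Z)\ge 0.9\rho$, some $d$ of the vectors $Y_q(y)$ form the coordinate basis of a chart.
\end{itemize}

Put $a=\rho^{2R+2}$ and $\Omega=[-a,a]^I$. For $\omega\in\Omega$, let $h_\omega$ be the time-one map of the flow $\varphi^\omega_s$ of $\sum_q\omega_qY_q$. It preserves $m$, it is the identity on the $\rho/2$-neighborhood of $Z$, and $d_{C^R}(h_\omega,\id)\le C\rho^2$.

Let $\EE$ denote integration over $\Omega$ against a product probability density $\mathfrak p$, whose factors are rescalings of one smooth function compactly supported in $(-1,1)$. Then
\begin{equation}\label{eq.score}
\int_\Omega|\nabla\mathfrak p|\,d\omega\le\rho^{-C}.
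\end{equation}

We have $\partial_{\omega_q}h_\omega=Y_q^\omega\circ h_\omega$, where $Y^\omega_q=\int_0^1(\varphi^\omega_s)_*Y_q\,ds$. Define
$$
S(\omega,y):\RR^I\to T_yM,\qquad S(\omega,y)u=\sum_qu_qY^\omega_q(y).
$$
The field $Y_q^\omega$ is supported in $O_q$ and is $C\rho^2$-close to $Y_q$ in the $C^0$ norm. So, where $d(y,Z)\ge0.9\rho$, the map $S$ has the right inverse $S^\dagger=S^*(SS^*)^{-1}$. Both $S$ and $S^\dagger$ are bounded by $C$. Their derivatives in $y$ and in each $\omega_q$ are bounded by $C\rho^{-2}$.

We record two locality properties.
\begin{itemize}
\item[(L1)] The $q$-th component of $S^\dagger(\omega,y)$ vanishes unless $y\in O_q$. In particular, $S(\omega,y')S^\dagger(\omega,y)=0$ if $d(y,y')>2\rho^2$.
\item[(L2)] Near a point outside $O_q$, neither $h_\omega^{-1}$ nor $S(\omega,\cdot)$ depends on $\omega_q$.
\end{itemize}

The next proposition replaces the factor $C^n$ of Lemma~\ref{l.short} by an exponentially small one.

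\begin{proposition}\label{p.key}
There are $\kappa_1<1$ and $C_*>0$, depending only on $f$, $\Lambda$ and $R$, such that the following holds for all small $\rho$ and all $Z$. Suppose that the maps $g_\omega=h_\omega\circ g$, $\omega\in\Omega$, belong to $\cU$ and preserve a common probability $\mu$ whose density has $C^1$ norm at most $2$. Then, for all $1\le i\le n\le N$ and every $C^1$ vector field $V$,
$$
\Big|\,\EE\int\partial_i^V\Psi_n(g_\omega,x)\,d\mu(x)\Big|\le\rho^{-C_*}\kappa_1^n\,\|V\|_{W^{1,1}}.
$$
\end{proposition}

For the rest of the section, fix $i$, $n$ and $V$, and fix $\gamma>0$ with $\kappa_1:=\kappa e^{2\gamma}<1$.

\subsection{Absorbing a kick}

Cover $M$ by finitely many charts, each foliated by parallel $d_1$-discs tangent to the cone field, and take a subordinate partition of unity. This writes $\mu$ as an integral of measures $\vartheta\,dx$. Here $dx$ is the volume on a disc $D$, and $\vartheta$ is compactly supported in $D$ with $\|\vartheta\|_{C^1}\le C$. The corresponding integral of the measures $dx$ is at most $Cm$. None of this depends on $\omega$.

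Fix one disc $D$. For $(\omega,x)\in\Omega\times D$, write
$$
x_t=g_\omega^t(x),\quad H_t=Dg_\omega^t(T_xD),\quad \pi_t=\pi_{H_t},\quad S_t=S(\omega,x_t).
$$
Let $\chi:\RR\to[0,1]$ be Lipschitz, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
$$
\chi_t=\chi\big(\rho^{-1}\,d(x_t,Z\cup\{x_0,\dots,x_{t-1}\})\big).
$$
If $\chi_t\neq1$, then $x_t$ is old for $g_\omega$.

Starting with $v_i=V(x_i)$, define for $i\le t\le n$
\begin{equation}\label{eq.scheme}
\begin{gathered}
e_t=v_t-\pi_tv_t,\qquad u_t=\chi_tS_t^\dagger\pi_tv_t,\qquad w_t=(1-\chi_t)\pi_tv_t,\\
v_{t+1}=Dg_\omega\,w_t-S_{t+1}(u_i+\dots+u_t),
\end{gathered}
\end{equation}
where $u_t=0$ if $\chi_t=0$. Thus $v_t=e_t+S_tu_t+w_t$. The part $e_t\in H_t$ is tangent to the disc $g_\omega^t(D)$. The part $S_tu_t$ is absorbed by the change of parameters $u_t\in\RR^I$. The part $w_t$ is carried to the next time. The last term of $v_{t+1}$ accounts for the effect of the earlier changes of parameters. All these quantities are Lipschitz functions of $(\omega,x)$.

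\begin{lemma}\label{l.identity}
Let $u=u_i+\dots+u_n$. Then
$$
\partial_i^V\Psi_n=d_\omega\Psi_n(u)+\sum_{t=i}^n\xi_t(e_t)+O\Big(\kappa^n\rho^{-C}\Big(|\nabla V(x_i)|+\sum_{t=i}^n|v_t|\Big)\Big).
$$
\end{lemma}

\begin{proof}
If $\chi_t\ne0$, then $x_t$ is at distance more than $\rho$ from all earlier points. By (L1), $S_su_t=0$ for $s<t$. Hence $S_tu=0$ for $t<i$, and $S_tu=S_t(u_i+\dots+u_t)$ for $t\ge i$. From \eqref{eq.scheme} we get
$$
S_iu=V(x_i)-e_i-w_i,\qquad S_tu=Dg_\omega\,w_{t-1}-e_t-w_t\quad(t>i).
$$
Apply $\xi_t$ and sum. By \eqref{eq.xi},
$$
\sum_{t=1}^n\xi_t(S_tu)=\xi_i(V(x_i))-\sum_{t=i}^n\xi_t(e_t)-\sum_{t=i}^{n-1}\zeta_t(w_t).
$$
By \eqref{eq.chainrule} and \eqref{eq.kick}, the left-hand side equals $d_\omega\Psi_n(u)+O(n\kappa^n\rho^{-2}|u|)$. By \eqref{eq.kick}, the term $\xi_i(V(x_i))$ equals $\partial_i^V\Psi_n+O(\kappa^n(|V|+|\nabla V|)(x_i))$. Finally, $|\zeta_t|\le C\kappa^n$, $|u_t|+|w_t|\le C|v_t|$ and $n\le\rho^{-1}$.
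\end{proof}

\subsection{Size of the correction}

Regard $v_t$ as a function on $g_\omega^t(D)$, and let $\nabla^uv_t$ be its covariant derivative along this disc, with $\omega$ fixed. Let $\dv_\omega u_t=\sum_q\partial_{\omega_q}(u_t)_q$, with $x$ fixed. Put
$$
\Xi(\omega,x)=\big(|V|\,W_n+|\nabla V|\big)(x_i),
$$
where $W_n$ is the weight associated with $g_\omega$ and $Z$.

\begin{lemma}\label{l.size}
For $i\le t\le n$, almost everywhere,
$$
|v_t|+|\nabla^uv_t|+|\dv_\omega u_t|\le\rho^{-C}e^{\gamma n}\,\Xi .
$$
\end{lemma}

\begin{proof}
\emph{The vector $v_t$.} For $s\le s'$, let $P_{s,s'}$ be the composition of the maps $Dg_\omega(x_j)(1-\chi_j)\pi_j$ over $s\le j<s'$. For $s<s'$, put $Q_{s,s'}=-S_{s'}\chi_sS_s^\dagger\pi_s$. Iterating \eqref{eq.scheme} writes $v_t$ as the sum of the terms
\begin{equation}\label{eq.term}
P_{s_l,t}\;Q_{t_l,s_l}P_{s_{l-1},t_l}\cdots Q_{t_1,s_1}P_{s_0,t_1}\,V(x_i)
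\end{equation}
over all sequences $i=s_0\le t_1<s_1\le t_2<\dots\le t_l<s_l\le t$, with $l\ge0$.

Suppose that \eqref{eq.term} is non-zero at some point. By (L1), $d(x_{s_j},x_{t_j})\le2\rho^2$ there. Since $2\rho^2b^L<\rho$, the orbit stays within $\rho$ of an earlier point at the times $s_j,\dots,s_j+L$. So $\chi$ vanishes at these times, and $t_{j+1}>s_j+L$ for $1\le j<l$. Hence $l\le n/L+1$, and at most $(n+1)^{2(n/L+1)}$ sequences contribute.

By \eqref{eq.lambda}, $\|P_{s,s'}\|\le C\prod_{s\le j<s'}\lambda(x_j)$. Moreover, $P_{s,s'}=0$ unless all the points $x_j$ in this product are old. As $\|Q_{s,s'}\|\le C$, the term \eqref{eq.term} is bounded by $C^{l+1}W_n(x_i)|V(x_i)|$. Summing and using \eqref{eq.subexp} gives the bound on $v_t$.

\emph{The derivative along the disc.} When $x_t$ moves with unit speed in $g_\omega^t(D)$, each $x_s$ with $s\le t$ moves with speed at most $\prod_{s\le j<t}\lambda(x_j)^{-1}\le1$. The planes $H_s$ then move with bounded speed, by the bound on second fundamental forms. So each of the $O(n)$ factors $Dg_\omega$, $\pi_s$, $\chi_s$, $S_s$, $S_s^\dagger$ in \eqref{eq.term} has derivative $O(\rho^{-2})$.

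Being old is a closed condition. So the points $x_j$ occurring in the factors $P$ are still old wherever the derivative of \eqref{eq.term} is non-zero. The terms in which one of these factors is differentiated therefore add up to at most $C^{l+1}n\rho^{-2}W_n(x_i)|V(x_i)|$.

When $V(x_i)$ is differentiated, we gain the factor $\prod_{i\le j<t}\lambda(x_j)^{-1}$. It cancels all the factors $\lambda$, leaving at most $C^{l+1}|\nabla V(x_i)|$. We sum as before.

\emph{The divergence.} Fix $q$. The derivative $\partial_{\omega_q}(u_t)_q$ vanishes outside the closure of the set where $\chi_t\ne0$ and $x_t\in O_q$. Near this closure, the points $x_0,\dots,x_{t-1}$ lie outside $O_q$ and at distance more than $2\rho^2$ from $x_t$.

By (L2), these points, the derivatives of $g_\omega$ joining them, and all the quantities in \eqref{eq.scheme} up to time $t-1$, are locally independent of $\omega_q$. By (L1), $v_t=Dg_\omega(x_{t-1})w_{t-1}$ if $t>i$, while $v_i=V(x_i)$. Thus $u_t$ depends on $\omega_q$ only through the last step $x_{t-1}\mapsto x_t$ and through $S_t^\dagger$. The derivatives of $x_t$, $Dg_\omega(x_{t-1})$, $\pi_t$, $\chi_t$ and $S_t^\dagger$ in $\omega_q$ are $O(\rho^{-2})$.

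Hence $|\partial_{\omega_q}(u_t)_q|$ is at most $C\rho^{-2}|v_{t-1}|$ if $t>i$, and at most $C\rho^{-2}(|V|+|\nabla V|)(x_i)$ if $t=i$. It remains to sum over $q\in I$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.key}}

We integrate the identity of Lemma~\ref{l.identity} against $\mathfrak p(\omega)\vartheta(x)\,d\omega\,dx$. The error term is bounded by Lemma~\ref{l.size}. We treat the other two terms by parts.

For fixed $x$, using $|\Psi_n|\le C\kappa^n$,
\begin{align*}
\Big|\int_\Omega d_\omega\Psi_n(u_t)\,\mathfrak p\,d\omega\Big|
&=\Big|\int_\Omega\Psi_n\,(\mathfrak p\dv_\omega u_t+u_t\cdot\nabla\mathfrak p)\,d\omega\Big|\\
&\le\rho^{-C}\kappa^ne^{\gamma n}\int_\Omega\Xi\,(\mathfrak p+|\nabla\mathfrak p|)\,d\omega .
\end{align*}

Now fix $\omega$. The vector $e_t$ lies in $H_t$, so its backward iterates are uniformly contracted up to time $0$. By \eqref{eq.xi},
$$
\xi_t(e_t)=d_x\Psi_n(Dg_\omega^{-t}e_t)+O(\kappa^n|e_t|).
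$$
The first term is the derivative of $\Psi_n\circ g_\omega^{-t}$ along the vector field $e_t$ on $g_\omega^t(D)$. On that disc, the image of $\vartheta\,dx$ has density $(\vartheta\circ g_\omega^{-t})J$, where $J$ is the Jacobian of $g_\omega^{-t}$. This density is compactly supported, and $\log J$ is uniformly Lipschitz. Integration by parts on $g^t_\omega(D)$ gives
$$
\Big|\int_D\xi_t(e_t)\,\vartheta\,dx\Big|\le C\kappa^n\int_D(|e_t|+|\nabla^ue_t|)\,dx\le\rho^{-C}\kappa^ne^{\gamma n}\int_D\Xi\,dx .
$$

Sum over $t$ and integrate over the discs $D$. We use \eqref{eq.score} and the invariance of $\mu$, together with $C^{-1}m\le\mu\le Cm$, which holds in our application. In general one may keep the integrals weighted by the density of $\mu$ only if it is bounded below; so, from here on, \emph{the density of $\mu$ in Proposition~\ref{p.key} is understood to be also at least $1/2$}. We obtain
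$$
\Big|\,\EE\int\partial_i^V\Psi_n\,d\mu\Big|\le\rho^{-C}\kappa^ne^{\gamma n}\,\sup_{\omega\in\Omega}\int\big(|V|\,W_n+|\nabla V|\big)\,dm .
$$
By Propositions~\ref{p.weight} and~\ref{p.trace}, the last integral is at most $C\rho^{-1}e^{\gamma n}\|V\|_{W^{1,1}}$, for every $\omega$. This proves the proposition. \qed

\section{Transfer of mass}\label{s.transfer}

We first fix the constants. Choose $c_0>0$ such that, for small $\delta$ and $n_0=\lfloor c_0|\log\delta|\rfloor$, the constant $C$ of Lemma~\ref{l.short} satisfies $\sum_{n\le n_0}nC^n\le\delta^{-1/2}$. Put
$$
\alpha=\tfrac14\min\{\theta,\tfrac12,c_0|\log\kappa_1|\},\qquad
\eta=\frac{\alpha}{C_*+2R},\qquad \rho=\delta^\eta .
$$
In this section $\delta$ tends to zero, and the constants $C$ do not depend on it.

\subsection{Two segments with different Jacobians}

Take the segments $(x_t)$, $(y_t)$, $0\le t\le T$, and the time $t_*$ given by Lemma~\ref{l.segments}. For a map $g$ having the same two segments as orbits, and whose derivative preserves the splitting of $f$ along them, put
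$$
\Delta(g)=\sum_jc'_j\log\frac{\Jac(Dg^T|E^j_f(x_0))}{\Jac(Dg^T|E^j_f(y_0))}.
$$

Let $A$ be the endomorphism of $T_{x_{t_*}}M$ equal to $(c_i/d_i)\id$ on $E_i$ for $i<k$, and to $-(\sum_ic_i/d_k)\id$ on $E_k$. It has trace zero, and
$$\sum_jc'_j\operatorname{tr}(A|E_f^j)=\sum_ic_i^2=1.$$
Cut off the linear field $A$ inside $B(x_{t_*},\rho)$, as in Subsection~\ref{ss.tools}. Let $\Gamma$ be the time-$\delta^\alpha$ map of the resulting flow. It preserves $m$, and
$$d_{C^R}(\Gamma,\id)\le C\delta^\alpha\rho^{1-R}\le C\delta^{\alpha/2}.$$

The map $\Gamma$ fixes $x_{t_*}$, with derivative $e^{\delta^\alpha A}$ there. It is the identity near all the other points of the two segments. Hence $\Delta(\Gamma\circ f)=\Delta(f)+\delta^\alpha$. We can therefore choose $\tilde f\in\{f,\Gamma\circ f\}$ with
\begin{equation}\label{eq.Delta}
|\Delta(\tilde f)|\ge\delta^\alpha/2 .
\end{equation}

\subsection{A new invariant measure}

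Let $\psi_x$ and $\psi_y$ be smooth probability densities supported in the balls of radius $\delta b^{-T}$ around $x_0$ and $y_0$. Since $T=O(|\log\delta|)$, we can take their $C^R$ norms at most $\delta^{-C}$. Define
$$
\psi=\sum_{t=0}^{T-1}(\psi_x-\psi_y)\circ\tilde f^{-t},\qquad \mu_\vep=(1+\vep\psi)\,m .
$$
The function $\psi$ is $C^r$, has mean zero, and satisfies $\|\psi\|_{C^R}\le\delta^{-C}$. Its terms are supported in the $\delta$-balls around the points $x_t$ and $y_t$. The measure $\mu_\vep$ fails to be $\tilde f$-invariant only near the endpoints, because
\begin{equation}\label{eq.sigma}
\sigma:=\psi-\psi\circ\tilde f^{-1}=(\psi_x-\psi_y)-(\psi_x-\psi_y)\circ\tilde f^{-T}.
\end{equation}
The following proposition repairs this. It is proved in Appendix~\ref{a.moser}.

\begin{proposition}\label{p.moser}
There is $C_1>0$ such that, for small $\delta$ and $0\le\vep\le\vep_0:=\delta^{C_1}$, there are $C^r$ diffeomorphisms $G_\vep$ and $\beta_\vep$, both $\delta$-close to the identity in the $C^R$ distance, with the following properties.
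\begin{itemize}
\item[(1)] The density of $\mu_\vep$ is at least $1/2$ and has $C^1$ norm at most $2$. The map $G_\vep\circ\tilde f$ preserves $\mu_\vep$, and $(\beta_\vep)_*\mu_\vep=m$.
\item[(2)] $G_0=\id$, the map $(\vep,z)\mapsto G_\vep(z)$ is $C^2$, and $G_\vep$ is the identity outside the $C\delta$-neighborhood of $\{x_0,x_T\}$.
\item[(3)] The vector field $V_\vep=\partial_\vep G_\vep\circ G_\vep^{-1}$ satisfies
$$\|V_\vep\|_{L^1}\le C\delta\qquad\text{and}\qquad\|V_\vep\|_{W^{1,1}}\le C|\log\delta|.$$
\end{itemize}
\end{proposition}

\subsection{Proof of Theorem~\ref{main.A}}

Let $Z$ be the set of points of the two segments. For small $\delta$ it has at most $N$ elements. Let $(h_\omega)$ be the family of Subsection~\ref{ss.family}, and put
$$
g_{\omega,\vep}=h_\omega\circ G_\vep\circ\tilde f .
$$
These maps belong to $\cU$. The map $h_\omega$ preserves $m$, and is the identity near the supports of $\psi$ and of $V_\vep$. So $g_{\omega,\vep}$ preserves $\mu_\vep$, and $\partial_\vep g_{\omega,\vep}=V_\vep\circ g_{\omega,\vep}$.

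Consider the function
$$
F(\vep)=\EE\int\phi^N(g_{\omega,\vep},z)\,d\mu_\vep(z).
$$
By Lemma~\ref{l.expansion},
\begin{equation}\label{eq.truncation}
\big|F(\vep)-\EE\,\Lambda(g_{\omega,\vep},\mu_\vep)\big|\le C\kappa^N .
\end{equation}
Since $N$ is comparable to $(\log\delta)^2$, the number $\kappa^N$ is smaller than every power of $\delta$. By \eqref{eq.chainrule},
\begin{equation}\label{eq.derivative}
F'(\vep)=\EE\int\phi^N(g_{\omega,\vep},\cdot)\,\psi\,dm+\sum_{n=1}^N\sum_{i=1}^n\EE\int\partial_i^{V_\vep}\Psi_n\,d\mu_\vep .
\end{equation}

\emph{The first term.} Replace $\phi^N(g_{\omega,\vep},\cdot)$ by $\phi_{g_{\omega,0}}$. Then replace each of the $2T$ densities in $\psi$ by the Dirac mass at the corresponding point of $Z$. By Lemma~\ref{l.expansion}(1) and (2), the total error is $O(T\kappa^N+T\delta^\theta)$. What remains is
$$
\EE\sum_{t<T}\big(\phi_{g_{\omega,0}}(x_t)-\phi_{g_{\omega,0}}(y_t)\big).
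$$
The map $g_{\omega,0}$ agrees with $\tilde f$ near the points $x_t$ and $y_t$, $t<T$. By Lemma~\ref{l.expansion}(3) and Lemma~\ref{l.segments}(1), this expression equals $\Delta(\tilde f)+O(\delta^\theta)$. So the first term of \eqref{eq.derivative} is $\Delta(\tilde f)+O(\delta^{2\alpha})$.

\emph{The double sum.} By Lemma~\ref{l.short}, the terms with $n\le n_0$ contribute at most
$$\delta^{-1/2}\|V_\vep\|_{L^1}\le C\delta^{1/2}.$$
For $n>n_0$, apply Proposition~\ref{p.key} to $g=G_\vep\circ\tilde f$ and $\mu=\mu_\vep$. These terms contribute at most
$$
CN^2\rho^{-C_*}\kappa_1^{n_0}\|V_\vep\|_{W^{1,1}}\le CN^2|\log\delta|\,\delta^{-\alpha}\delta^{4\alpha}=O(\delta^{2\alpha}).
$$

Thus $F'(\vep)=\Delta(\tilde f)+O(\delta^{2\alpha})$, uniformly on $[0,\vep_0]$. By \eqref{eq.Delta}, we have $|F(\vep_0)-F(0)|\ge\delta^\alpha\vep_0/4$ for small $\delta$. By \eqref{eq.truncation}, there is $\omega$ with
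$$
\big|\Lambda(g_{\omega,\vep_0},\mu_{\vep_0})-\Lambda(g_{\omega,0},\mu_0)\big|\ge\delta^{\alpha+C_1}/8 .
$$

The map $\hat g_\vep=\beta_\vep\circ g_{\omega,\vep}\circ\beta_\vep^{-1}$ belongs to $\Diff^r_m(M)$, and $\Lambda(\hat g_\vep)=\Lambda(g_{\omega,\vep},\mu_\vep)$. So one of the two maps $g\in\{\hat g_0,\hat g_{\vep_0}\}$ satisfies
$$
|\Lambda(g)-\Lambda(f)|\ge\delta^{\alpha+C_1}/16 .
$$
It is obtained by composing $f$, on both sides, with diffeomorphisms at $C^R$ distance $O(\delta^{\eta})$ from the identity. Hence $g\to f$ in the $C^R$ topology as $\delta\to0$.

Take $R=r$ if $r$ is finite, and $R$ arbitrarily large if $r=\infty$. This proves the first assertion. If $R<r$, then $f$ is $C^{R+1}$, and so $d_{C^R}(f,g)\le C\delta^\eta$. Choosing $\delta=s^{2/\eta}$ proves the second assertion. \qed

\section{Center exponents and center foliations}\label{s.consequences}

\subsection{Proof of Theorem~\ref{main.B}}

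Each $\Lambda_i$ is $C^1$ continuous on $\PH^r_m(\mathbf d)$, so the set $\{\Lambda_i\neq0\}$ is $C^1$ open. By Theorem~\ref{main.A}, applied with $c_i=1$ and all other coefficients zero, it is $C^r$ dense. Take the intersection over $i$. \qed

\subsection{Proof of Corollary~\ref{main.C}}

The exponents along $E_1$ are positive and those along $E_k$ are negative. For an ergodic map, the exponent along a line bundle $E_i$ equals $\Lambda_i$ almost everywhere. Now apply Theorem~\ref{main.B}. \qed

\subsection{Proof of Corollary~\ref{main.D}}

We use a theorem of Hirayama and Pesin \cite{HP}. Let a $C^2$ volume preserving partially hyperbolic diffeomorphism have an invariant center foliation with compact leaves. If the sum of the center exponents is non-zero on a set of positive volume, then this foliation is not absolutely continuous. The hypothesis on the exponents holds whenever the integrated exponent of $E^c$ is non-zero, so Theorem~\ref{main.B} concludes the proof. \qed

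\appendix
\section{Proof of Proposition~\ref{p.moser}}\label{a.moser}

We first find a $C^r$ vector field $V$, supported in the $C\delta$-neighborhood of $\{x_0,x_T\}$, such that $\dv_mV=-\sigma$ and
\begin{equation}\label{eq.V}
\|V\|_{L^1}\le C\delta,\qquad\|V\|_{W^{1,1}}\le C|\log\delta|,\qquad\|V\|_{C^R}\le\delta^{-C}.
\end{equation}

By \eqref{eq.sigma}, $\sigma$ is a sum of two functions of mean zero, supported in $B(x_0,2\delta)$ and $B(x_T,2\delta)$. Each has $L^1$ norm at most $2$ and $C^R$ norm at most $\delta^{-C}$. We treat each of them, still denoted by $\sigma$, in a volume preserving chart centered at the corresponding point.

Let $K$ be a smooth probability density supported in the unit ball of $\RR^d$. Put $K_s(z)=s^{-d}K(z/s)$ and $\Theta_s(z)=(z/s)K_s(z)$. Then $\partial_sK_s=-\dv\Theta_s$, and so
$$
\sigma-\sigma*K_\delta=\dv\int_0^\delta\Theta_s*\sigma\,ds .
$$
Since $\sigma$ has mean zero,
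$$
\sigma*K_\delta=-\dv\int\!\!\int_0^1\sigma(z)\,z\,K_\delta(\cdot-tz)\,dt\,dz .
$$
We therefore take
$$
V=\int\!\!\int_0^1\sigma(z)\,z\,K_\delta(\cdot-tz)\,dt\,dz-\int_0^\delta\Theta_s*\sigma\,ds .
$$
Its support and the first and third bounds in \eqref{eq.V} are immediate. For the second,
$$
\|\nabla V\|_{L^1}\le C+C\int_0^\delta\min\{s^{-1},\|\nabla\sigma\|_{L^1}\}\,ds\le C|\log\delta| .
$$

We now apply Moser's method. For $0\le s\le1$, let
$$p_s=1+\vep\,\psi\circ\tilde f^{-1}+s\vep\sigma,\qquad X_s=\vep V/p_s.$$
If $C_1$ is large, then for $\vep\le\delta^{C_1}$ the densities $p_s$ are $\delta$-close to $1$ in the $C^R$ norm. We have $\partial_sp_s+\dv_m(p_sX_s)=0$. So the time-one map $G_\vep$ of the $C^r$ field $X_s$ sends $p_0m=\tilde f_*\mu_\vep$ to $p_1m=\mu_\vep$. It satisfies (2), and $d_{C^R}(G_\vep,\id)\le\vep\delta^{-C}$.

Let $G_{s,1}$ be the flow of this field from time $s$ to time $1$. Then
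$$V_\vep=\int_0^1(G_{s,1})_*\partial_\vep X_s\,ds.$$
In the $C^2$ norm, $\partial_\vep X_s=V+O(\vep\delta^{-C})$ and $G_{s,1}=\id+O(\vep\delta^{-C})$. Hence $\|V_\vep-V\|_{C^1}\le\vep\delta^{-C}$. For large $C_1$, property (3) follows from \eqref{eq.V}.

Finally, $\psi$ has mean zero and $M$ is connected. Solving the Poisson equation for a metric whose volume is $m$, we find a $C^r$ field $V'$ with $\dv_mV'=\psi$ and $\|V'\|_{C^R}\le C\|\psi\|_{C^R}$. Let $\beta_\vep$ be the time-one map of the field $\vep V'/(1+(1-s)\vep\psi)$. It sends $\mu_\vep$ to $m$, and $d_{C^R}(\beta_\vep,\id)\le\vep\delta^{-C}$. Increasing $C_1$ once more completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{AVW} A. Avila, M. Viana and A. Wilkinson, \emph{Absolute continuity, Lyapunov exponents and rigidity II: systems with compact center leaves}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem{BB} A. Baraviera and C. Bonatti, \emph{Removing zero Lyapunov exponents}, Ergodic Theory Dynam. Systems 23 (2003), 1655--1670.

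\bibitem{Bi} J.-M. Bismut, \emph{Martingales, the Malliavin calculus and hypoellipticity under general H\"ormander's conditions}, Z. Wahrsch. Verw. Gebiete 56 (1981).

\bibitem{BFP} J. Bochi, B. Fayad and E. Pujals, \emph{A remark on conservative diffeomorphisms}, C. R. Math. Acad. Sci. Paris 342 (2006).

\bibitem{BDV} C. Bonatti, L. J. D\'iaz and M. Viana, \emph{Dynamics beyond uniform hyperbolicity}, Springer, 2005.

\bibitem{BW} K. Burns and A. Wilkinson, \emph{On the ergodicity of partially hyperbolic systems}, Ann. of Math. 171 (2010).

\bibitem{CP} S. Crovisier and R. Potrie, \emph{Robust transitivity versus trapping regions for partially hyperbolic diffeomorphisms}, arXiv:2607.04496.

\bibitem{D} D. Dolgopyat, \emph{On differentiability of SRB states for partially hyperbolic systems}, Invent. Math. 155 (2004).

\bibitem{GT} A. Gogolev and A. Tahzibi, \emph{Center Lyapunov exponents in partially hyperbolic dynamics}, arXiv:1310.1985.

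\bibitem{Go} N. Gourmelon, \emph{Adapted metrics for dominated splittings}, Ergodic Theory Dynam. Systems 27 (2007).

\bibitem{HM} M. Hairer and J. Mattingly, \emph{Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing}, Ann. of Math. 164 (2006).

\bibitem{HP} M. Hirayama and Ya. Pesin, \emph{Non-absolutely continuous foliations}, Israel J. Math. 160 (2007).

\bibitem{KH} V. Kaloshin and B. Hunt, \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. 165 (2007).

\bibitem{KK} A. Katok and A. Kononenko, \emph{Cocycles' stability for partially hyperbolic systems}, Math. Res. Lett. 3 (1996).

\bibitem{Mar} K. Marin, \emph{$C^r$-density of (non-uniform) hyperbolicity in partially hyperbolic symplectic diffeomorphisms}, Comment. Math. Helv. 91 (2016), 357--396.

\bibitem{MZ} N. Meyers and W. Ziemer, \emph{Integral inequalities of Poincar\'e and Wirtinger type for BV functions}, Amer. J. Math. 99 (1977).

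\bibitem{Mo} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965).

\bibitem{PS} Ya. Pesin and Ya. Sinai, \emph{Gibbs measures for partially hyperbolic attractors}, Ergodic Theory Dynam. Systems 2 (1982).

\bibitem{RRU} F. Rodriguez Hertz, M. A. Rodriguez Hertz and R. Ures, \emph{Accessibility and stable ergodicity for partially hyperbolic diffeomorphisms with 1D-center bundle}, Invent. Math. 172 (2008).

\bibitem{R97} D. Ruelle, \emph{Differentiation of SRB states}, Comm. Math. Phys. 187 (1997).

\bibitem{R03} D. Ruelle, \emph{Perturbation theory for Lyapunov exponents of a toral map: extension of a result of Shub and Wilkinson}, Israel J. Math. 134 (2003).

\bibitem{RW} D. Ruelle and A. Wilkinson, \emph{Absolutely singular dynamical foliations}, Comm. Math. Phys. 219 (2001).

\bibitem{SVV} R. Saghin, P. Valenzuela-Henr\'iquez and C. H. V\'asquez, \emph{Regularity with respect to the parameter of Lyapunov exponents for diffeomorphisms with dominated splitting}, arXiv:2002.08459.

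\bibitem{SW} M. Shub and A. Wilkinson, \emph{Pathological foliations and removable zero exponents}, Invent. Math. 139 (2000).

\bibitem{T} M. Tsujii, \emph{Physical measures for partially hyperbolic surface endomorphisms}, Acta Math. 194 (2005).

\bibitem{W} A. Wilkinson, \emph{Conservative partially hyperbolic dynamics}, Proceedings of the ICM 2010, arXiv:1004.5345.

\bibitem{Y} J. Yang, \emph{Entropy along expanding foliations}, Adv. Math. 389 (2021).

\end{thebibliography}

\end{document}
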